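\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\CP}{\C\mathrm{P}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\loc}{\mathrm{C}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\bs}{{\boldsymbol{\sigma}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\fix}{Fix}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{On the Hofer--Zehnder conjecture on toric orbifolds}
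\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the homological Hofer--Zehnder conjecture for every compact symplectic toric orbifold: a Hamiltonian diffeomorphism whose homology count of fixed points exceeds the rank of the Chen--Ruan cohomology has infinitely many periodic points. The symplectic class is arbitrary, and the count may be taken over any field whose characteristic divides no isotropy order. This contains the theorems of Allais on weighted projective spaces and of Bai--Xu on toric manifolds.
\end{abstract}
\maketitle

\section{Introduction}

This article deals with periodic points on compact toric orbifolds, which we present as symplectic reductions. Let a torus $K=\kk/\Lambda$ of dimension $k\geq1$ act on $V=\C^d$ by $e^\lambda z:=(e^{2i\pi a_j(\lambda)}z_j)_j$, the integral weights $a_j$ lying in an open half-space of $\kk^*$. The moment map is
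\[
\mu(z):=\pi\sum_j|z_j|^2a_j .
\]
We fix a regular value $\tau$ in its image and set $Z:=\mu^{-1}(\tau)$ and $M:=Z/K$. Every compact symplectic toric orbifold is of this form \cite{LT}; the group is made connected by adding redundant inequalities to the labelled polytope. Let $\Gamma_x\subset K$ be the isotropy group of $x\in M$. The \emph{vertices} of $M$ are the fixed points of the toric action, and
\[
r(M):=\sum_{x\text{ vertex}}|\Gamma_x|
\]
is the rank of the Chen--Ruan cohomology of $M$. The case $k=1$ is that of the weighted projective spaces $\CP(\mathbf q)$, for which $r(M)=\sum_jq_j$. A Hamiltonian diffeomorphism $\varphi$ of $M$ is induced by the time-one map $\Phi$ of a compactly supported $K$-invariant Hamiltonian on $V$.

Franks proved that an area preserving diffeomorphism of the sphere has two or infinitely many periodic points \cite{Fra}. Hofer and Zehnder conjectured that, in any dimension, more fixed points than topology requires should force infinitely many periodic points \cite[p.~263]{HZ}. Shelukhin established a homological form of the conjecture for monotone manifolds with semisimple quantum homology \cite{She}; see \cite{AL} and \cite{BSWX} for the removal of monotonicity. Allais found a proof by generating functions for $\CP^d$ \cite{All1} and extended it to weighted projective spaces \cite{All2}. Bai and Xu treated all toric \emph{manifolds} by means of symplectic vortices \cite{BX}. We prove a common extension of the last two results.

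A field $\F$ is \emph{tame} if its characteristic divides no $|\Gamma_x|$. Let $x=[z]$ be an isolated fixed point of $\varphi$. Each of the $|\Gamma_x|$ elements $g\in K$ with $\Phi z=gz$ defines a \emph{lift} $\psi_g$ of $\varphi$ at $x$, the germ induced by $g^{-1}\Phi$ on a uniformizing chart. Its local homology $\loc(\psi_g;\F)$ is a representation of $\Gamma_x$ (Appendix~\ref{se:local}). The homology count is
\[
N(\varphi;\F):=\sum_{x\in\fix(\varphi)}O(x;\F),\qquad
O(x;\F):=\sum_g\dim\loc(\psi_g;\F)^{\Gamma_x}.
\]
This is the count of \cite{All2} on $\CP(\mathbf q)$ and that of \cite{She,BX} on manifolds.

\begin{thm}\label{thm:main}
Let $\varphi$ be a Hamiltonian diffeomorphism of a compact toric orbifold $M$ with finitely many fixed points, and let $\F$ be a tame field. Then $N(\varphi;\F)\geq r(M)$. If $N(\varphi;\F)>r(M)$, then $\varphi$ has infinitely many periodic points. More precisely, in that case:
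\begin{enumerate}
\item if $\F$ has characteristic $0$, every large prime is the minimal period of a point;
\item if $\F$ has characteristic $p$, infinitely many points have a power of $p$ as their minimal period.
\end{enumerate}
\end{thm}

The case $k=1$ is \cite[Theorem~1.2]{All2}. For manifolds we recover the theorem of \cite{BX}, whose proof uses large primes, and obtain it in every characteristic. No rationality, Fano or semisimplicity assumption is made.

A fixed point $x$ is \emph{non-degenerate} if no $\ud\psi_g$ has the eigenvalue $1$. We then call it \emph{orientable} if $\det(1-\ud\psi_g)>0$ on the $\chi$-isotypic part of the tangent space, for every $g$ and every non-trivial character $\chi:\Gamma_x\to\{\pm1\}$. This is automatic if $|\Gamma_x|$ is odd or if $x$ is elliptic, and it implies $O(x;\F)=|\Gamma_x|$. For such points the multiplicities can be dropped altogether.

\begin{cor}\label{cor:main}
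Assume that every fixed point of $\varphi$ is non-degenerate and orientable. If $\varphi$ has more fixed points than $M$ has vertices, then it has infinitely many periodic points.
\end{cor}

Some orientation condition is needed for the equality $O(x;\F)=|\Gamma_x|$, although none appears in \cite{All2}: a saddle at the cone point of $\CP(1,2)$ has $O(x;\Q)=1$ by Lemma~\ref{lem:nondeg}. We do not know whether Corollary~\ref{cor:main} holds without orientability, nor whether Theorem~\ref{thm:main} holds for fields that are not tame.

The plan of the proof is Shelukhin's: a Smith inequality is played against an upper bound coming from semisimplicity. We use families of generating functions parametrized by $\kk$, as introduced by Givental \cite{Giv}. Our product and our study of the $\Z/p$-fixed loci are modelled on \cite{All1,All2}. The upper bound combines the duality argument of Entov--Polterovich \cite{EP} with the factorization argument of Kislev--Shelukhin \cite{KS}.

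When $k>1$, the action spectrum may be dense and the homology of an action window is infinite dimensional. We let $\Lambda$ act on it, extend scalars to the fraction field of $\F[\Lambda]$, and measure the result by its length over a Novikov ring. This extension of scalars plays the role of the generic deformations of \cite{GW,BX}, and it makes the homology of the identity a product of fields in every tame characteristic.

\subsection*{Organization of the paper}
Section~\ref{se:prelim} sets up generating functions. Section~\ref{se:GF} constructs their homology and proves the upper bound (Theorem~\ref{thm:bound}). The Smith inequality is the subject of Section~\ref{se:smith}, and Section~\ref{se:proof} concludes. Appendix~\ref{se:local} contains what we need on local homology.

\section{Preliminaries}\label{se:prelim}

Throughout, $\F$ is tame and $r:=r(M)$.

\subsection{Equivariant homology and lengths}
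For a $K$-pair, $H^K(Y,Y')$ denotes the total homology of the homotopy fixed points of its singular chain complex over $\F$. For neighborhood retracts in manifolds, its part of degree $j$ is $H_{j+\dim\mathbb E/K}((Y,Y')\times_K\mathbb E)$, where $\mathbb E$ is a product of $k$ large odd spheres.

This homology theory is linear over $H^*(BK)=\F[u]$, where $u=(u_1,\dots,u_k)$. It has cross products and Thom isomorphisms for complex $K$-bundles, the zero section inducing multiplication by the Euler class. The Euler class of the weight $a_j$ is written $\bar a_j$. If all stabilizers are finite, of order invertible in $\F$, then $H^K_*(Y,Y')=H_{*-k}(Y/K,Y'/K)$. We use the same theory for $K\times\Z/p$.

Let $\F(\Lambda)$ be the fraction field of the group ring $\F[\Lambda]$, whose monomials are written $q^\nu$. Let $\cO$ be the ring of series $\sum c_iT^{s_i}$ with $c_i\in\F(\Lambda)$ and $0\leq s_i\to\infty$. It is a complete valuation ring; let $\LL$ be its fraction field. The finitely presented torsion $\cO$-modules are the finite sums $\bigoplus\cO/T^{c_i}$. They are stable under kernels, cokernels and extensions. On them the \emph{length} $\ell:=\sum c_i$ is additive and $\mathrm{Hom}(\cdot,\LL/\cO)$ is exact.

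\subsection{Generating functions of equivariant diffeomorphisms}
Let $\omega=\la i\cdot,\cdot\ra$, where $\la\cdot,\cdot\ra$ is the real inner product. Consider a Hermitian $K$-space $E$, an equivariant linear surjection $v:E\to V$ and an invariant function $F$ on $E$. At a point that is critical along the fibres of $v$, one has $\ud F=-\omega(w,\ud v)$ for a unique $w\in V$. We say that $F$ \emph{generates} $\Psi$ if the fibre-critical set is cut out transversally and $(w-v/2,w+v/2)$ maps it diffeomorphically onto the graph of $\Psi$. The critical points of $F|_{\ker v}$ then correspond to the fixed points of $\Psi$. If $F_1,F_2$ generate $\Psi_1,\Psi_2$, then
\[
F_1*F_2:=F_1+F_2+\tfrac12\omega(v_1,v_2),\qquad v:=v_1+v_2,
\]
generates $\Psi_2\Psi_1$, the extra fibre equation being $w_1+v_1/2=w_2-v_2/2$. The operation $*$ is associative.

A compactly supported, equivariant, $C^1$-small symplectomorphism is generated by
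\[
F_f(w,v):=f(w)-\omega(w,v)
\]
on $V\times V$, with $f$ invariant, compactly supported and $\|\ud^2f\|<1$. A \emph{tuple} is a sequence $\bs=(f_1,\dots,f_n)$ of such functions. Every $\Phi$ is generated by some $F_{f_1}*\dots*F_{f_n}$. Tuples are multiplied by concatenation, and $\bs^{-1}:=(-f_n,\dots,-f_1)$.

For $\lambda$ in a bounded set, choose an integer $D>\max_j|a_j(\lambda)|$. The function $\rho(\theta):=\cot\pi\theta-\sum_{|l|\leq D}\frac1{\pi(\theta-l)}$ is smooth on $[-D,D]$. Set
\begin{equation}\label{eq:R}
R_\lambda(v,\eta):=\sum_j\Big[\tfrac14\rho(a_j(\lambda))|v_j|^2+\sum_{|l|\leq D}\big(\pi(l-a_j(\lambda))|\eta_{j,l}|^2+\la\eta_{j,l},v_j\ra\big)\Big].
\end{equation}
Call $\lambda$ \emph{generic} if no $a_j(\lambda)$ is an integer. For such $\lambda$, eliminating $\eta$ leaves $\frac14\sum_j\cot(\pi a_j(\lambda))|v_j|^2$. Hence $R_\lambda$ generates $e^{-\lambda}$, and
\begin{equation}\label{eq:HJ}
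\partial_\lambda R_\lambda=-\mu(z)
\end{equation}
at the fibre-critical point over $(z,e^{-\lambda}z)$. Transversality holds for every $\lambda$, so both facts extend to all $\lambda$ by continuity.

\subsection{Uniqueness of quadratic models}
We need a canonical form of the uniqueness of quadratic generating functions (compare \cite{The}). A \emph{generating form} over a manifold $B$, with base $W$, is a smooth family of equivariant linear surjections $p_b:E\to W$ and invariant Hermitian forms $Q_b$ with $\ker p_b\cap\ker Q_b=0$. Let $\Sigma$ be the $Q$-orthogonal of $\ker p$. On $\Sigma$ one has $\ud Q=\xi\circ p$, and $(p,\xi)$ identifies $\Sigma$ with a Lagrangian subspace of $T^*W$. A \emph{morphism} is a smooth family of equivariant linear maps $\gamma:E\to E'$ with $p'\gamma=p$, $Q'\circ\gamma=Q$ and $\gamma\Sigma\subset\Sigma'$. To \emph{stabilize} is to add a non-degenerate Hermitian $K$-space on which $p=0$.

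\begin{lem}\label{lem:unique}
A morphism is injective and gives an orthogonal splitting $E'=\gamma E\oplus N$, where $N\subset\ker p'$ is non-degenerate. If $E$ and $E'$ have the same Lagrangians, there is a morphism from $E$ to a stabilization of $E'$. Any two morphisms become homotopic after stabilizing the target.
\end{lem}

\begin{proof}
A morphism preserves the perfect pairing between $\ker p$ and $E/\Sigma$. So it is injective, and the orthogonal $N$ of $\gamma E$ in $\ker p'$ is a complement of $\gamma E$. The radical of $N$ lies in $\ker p'\cap\ker Q'=0$.

Consider the equivariant families $\gamma_0$ with $p'\gamma_0=p$ that extend the identification $\Sigma\simeq\Sigma'$. They form a non-empty convex set. For each of them, $Q-Q'\circ\gamma_0=\la S\cdot,\cdot\ra$ with $S$ self-adjoint and $S\Sigma=0$. Let $\Pi$ be the Euclidean projection with kernel $\Sigma$. Then
\[
\big(\gamma_0,\tfrac12(\Pi+S),\tfrac12(\Pi-S)\big)
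\]
is a morphism to $E'\oplus(E,|\cdot|^2)\oplus(E,-|\cdot|^2)$, and it depends continuously on $\gamma_0$. If $\gamma_0$ is already a morphism, then $S=0$, and scaling $\Pi$ gives a homotopy to $(\gamma_0,0,0)$.
\end{proof}

The \emph{standard model} of size $n$ is $Q_\lambda=F_0*\dots*F_0*R_\lambda$, with $n$ factors $F_0$ and with $p=(v,w_1,\dots,w_n)$. Its space $\Sigma$ is parametrized by the chains $(z_0,\dots,z_n)\in V^{n+1}$: one has $w_j=\frac12(z_{j-1}+z_j)$, $v=e^{-\lambda}z_n-z_0$ and
\[
\ud Q=\sum_j\omega(z_j-z_{j-1},\ud w_j)-\tfrac12\omega(z_0+e^{-\lambda}z_n,\ud v).
\]
Given a bounded smooth map $\lambda:B\to\kk$, a \emph{model} with parameter $\lambda$ is a generating form with these Lagrangians and with $v$ independent of $b$. The description by chains shows that the following operations produce models and respect morphisms.
\begin{enumerate}
\item[(M1)] $Q*Q'$ is a model of size $n+n'$ over $B\times B'$ with parameter $\lambda+\lambda'$, once each $w_j'$ is replaced by $e^\lambda w_j'$.
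\item[(M2)] $-Q$, with $p=(-v,e^{-\lambda}w_n,\dots,e^{-\lambda}w_1)$, is a model with parameter $-\lambda$.
\item[(M3)] Removing one $w_j$ from $p$ gives a model of size $n-1$.
\end{enumerate}

\section{Generating functions homology}\label{se:GF}

\subsection{The action and the direct system}
Given a tuple $\bs$ and a model of the same size, the \emph{action} is the function
\[
\cA:=Q+\sum_jf_j(w_j)+\tau(\lambda)\quad\text{on }Y:=B\times\ker v .
\]
Let $Y^t:=\{\cA\leq t\}$. A morphism $\gamma$ identifies the action $\cA'$ of its target with $\cA\oplus Q'|_N$. Choose a maximal negative subbundle $N_-\subset N$. Its Thom isomorphism, taken relative to $\{Q'\leq a-b\}$ and followed by $(y,\eta)\mapsto\gamma y+\eta$, defines a map
\[
H^K(Y^b,Y^a)\to H^K(Y'^b,Y'^a).
\]
This map is functorial and depends only on the homotopy class of $\gamma$. By Lemma~\ref{lem:unique}, the models over bounded open sets $B\subset\kk$ give a filtered system, and we set
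\[
G^{(a,b]}(\bs):=\varinjlim H^K(Y^b,Y^a).
\]
The stabilizations of any family of models over sets exhausting $\kk$ are cofinal. The homology of a model over an arbitrary $B$ also maps canonically to $G^{(a,b]}(\bs)$: take a morphism to the pull-back of a stabilized standard model, then project.

Translation of $\lambda$ by $\nu\in\Lambda$ sends models to models and adds $\tau(\nu)$ to the action. This defines an operator $q^\nu$. The inclusion of the window $(a,b]$ in $(a+s,b+s]$ defines an operator $T^s$. Thus, for $c>0$,
\[
\cG_c(\bs):=\F(\Lambda)\otimes_{\F[\Lambda]}\bigoplus_{t\in\R}G^{(t-c,t]}(\bs)
\]
is a module over $(\cO/T^c)[u]$. The sequences of triples give exact triangles
\begin{equation}\label{eq:triangle}
\cG_c\xrightarrow{\ \mathsf i\ }\cG_{c+c'}\xrightarrow{\ \mathsf r\ }\cG_{c'}\xrightarrow{\ \partial\ }\cG_c ,
\end{equation}
and the composition $\mathsf{ir}:\cG_{c+c'}\to\cG_c\to\cG_{c+c'}$ is $T^{c'}$. By (M3), deleting a zero entry from $\bs$ does not change $\cG_c(\bs)$. We write $A_c:=\cG_c(\emptyset)$.

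\subsection{Short windows and local homology}
By \eqref{eq:HJ}, the critical points of $\cA$ over open subsets of $\kk$ are the pairs $(\lambda,z)$ with $z\in Z$ and $\Phi z=e^\lambda z$. Call $\bs$ \emph{regular} if $\fix(\varphi)$ is finite or $\bs=\emptyset$. In the first case the critical components are $K$-orbits, and modulo $\Lambda$ they correspond to the lifts at fixed points. In the second case they are the Morse--Bott manifolds $\{\lambda\}\times Z^{e^\lambda}$. In both cases there are finitely many components modulo $\Lambda$.

For a component $S$ of value $a$, let $\loc(S):=H^K(Y^a,Y^a\setminus S)$, which is unchanged by morphisms. Let $N(\bs)$ be the sum of the $\dim\loc(S)$ over the components modulo $\Lambda$. When $\fix(\varphi)$ is finite, $N(\bs)=N(\varphi;\F)$ by Lemma~\ref{lem:local}.

\begin{prop}\label{prop:short}
Let $\bs$ be regular. There is $\varepsilon>0$, independent of $\F$, such that for $c\leq\varepsilon$ and all $t$,
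\[
G^{(t-c,t]}(\bs)\simeq\bigoplus_{t-c<\cA(S)\leq t}\loc(S),
\]
compatibly with $u$, $q^\nu$ and $T^s$. In particular $\cG_c(\bs)\simeq(\cO/T^c)^{N(\bs)}$.
\end{prop}

\begin{proof}
Take first the standard model, with $\lambda$ in a compact set. The $\nabla f_j$ are bounded, so a point with $|\partial_y\cA|\leq1$ lies at bounded distance from the fibre-critical space of $(Q_\lambda,v)$. On that space $\partial_\lambda Q=-\mu(z)$ has norm comparable to $|y|^2$. Hence $|\ud\cA|\geq1$ outside a compact set. There is therefore a bounded invariant vector field $X$ such that $\ud\cA(X)$ is negative and bounded away from $0$ outside each neighborhood of the critical set. We take $X$ tangent to slices near isolated critical orbits, and equal to $-\nabla\cA$ near Morse--Bott components.

Choose $\varrho$ so that the closed $3\varrho$-balls about the critical parameters $\lambda$ are disjoint. Choose a locally finite $\Lambda$-periodic cover of $\kk$ by balls, carrying periodic models and vector fields as above. Choose also a periodic partition of unity with a single non-zero term on each $3\varrho$-ball. By Lemma~\ref{lem:unique}, a sufficiently stabilized model over a bounded set splits, over each ball, as the local model plus $|\eta_+|^2-|\eta_-|^2$. Extend each local field by $(-\eta_+,\eta_-)$ and patch.

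The resulting pseudo-gradient $X$ grows at most linearly in $y$. There is a constant $C_0$, independent of the large model, such that the $\lambda$-speed of $X$ is at most $C_0$, and $\ud\cA(X)\leq-1/C_0$ outside the $\varrho$-balls. Take $\varepsilon<\varrho/C_0^2$, smaller than every positive difference of critical values over one parameter. A trajectory staying in a window of length $\varepsilon$ then moves $\lambda$ by less than $4\varrho$, and it cannot cross a shell between the radii $\varrho$ and $2\varrho$.

We may restrict to sets $B$ that contain or miss each $3\varrho$-ball. Let $W\subset Y^t$ be the set of points converging to a component with value in $(t-c,t]$. It lies over the $2\varrho$-balls and is a disjoint union of closed sets, one for each such component. Excision and the flow give
\[
H^K(Y^t,Y^t\setminus W)\simeq\bigoplus\loc(S).
\]
Shrinking $\varepsilon$, we have $\loc(S)\simeq H^K(U\cap Y^a,U\cap Y^{a-\varepsilon})$, where $a=\cA(S)$ and the $U$ are disjoint isolating neighborhoods chosen periodically in the local models. These pairs give a section of $H^K(Y^t,Y^{t-c})\to\bigoplus\loc(S)$, compatible with morphisms and with $u$, $q^\nu$, $T^s$. The kernel comes from $H^K(Y^t\setminus W,Y^{t-c})$. By the second deformation lemma \cite[Ch.~I]{Cha}, the flow pushes $Y^t\setminus W$ into $Y^{t-c}$ over the $4\varrho$-neighborhood of $B$. So the kernel dies in the limit.
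\end{proof}

By \eqref{eq:triangle}, every $\cG_c(\bs)$ is then finitely presented. The function $h_\bs(c):=\ell(\cG_c(\bs))$ satisfies
\begin{equation}\label{eq:h}
h_\bs(c)\leq cN(\bs),\quad\text{with equality for }c\leq\varepsilon .
\end{equation}

\subsection{Composition morphisms}
In (M1), the action of $\bs\bs'$ restricts to $\cA\oplus\cA'$ on $Y\times Y'$. The cross product followed by this inclusion defines a product
\[
\cG_c(\bs)\otimes\cG_c(\bs')\to\cG_c(\bs\bs').
\]
It is well defined because a product of morphisms is a morphism. It is associative because $*$ is, it is $\cO[u]$-bilinear, and it commutes with $\mathsf r$.

Let $L:=\sum_j\sup|f_j|$. The actions of $\bs$ and of the zero tuple differ by at most $L$. So inclusions raising levels by $L$ give maps
\[
A_c\xrightarrow{\ \alpha\ }\cG_c(\bs)\xrightarrow{\ \beta\ }A_c,\qquad\beta\alpha=T^{2L}.
\]
They commute with \eqref{eq:triangle}, and $\beta(mm')=\beta(m)\beta(m')$.

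\begin{lem}\label{lem:cancel}
There are isomorphisms $\kappa:\cG_c(\bs\bs^{-1}\bs')\to\cG_c(\bs')$ such that $\kappa(mx)=\kappa(m)x$ and $\beta(m)=T^{2L}\kappa(m)$ for $m\in\cG_c(\bs\bs^{-1})$ and $x\in\cG_c(\bs')$.
\end{lem}

\begin{proof}
It suffices to cancel one adjacent pair $(f,-f)$ at a time. With $v=v_1+v_2$,
\[
F_f*F_{-f}=f(w)-f(w')+\omega(v_1,w-w'+v/2)-\omega(w',v).
\]
Write $f(w)-f(w')=\omega(g,w-w')$, where $g:=-i\int_0^1\nabla f(w'+s(w-w'))\,\ud s$. Then $F_f*F_{-f}=(F_0*F_0)\circ\Psi_f$ for the equivariant diffeomorphism
\[
\Psi_f(w,v_1,w',v_2):=(w+g/2,\ v_1+g,\ w'+g/2,\ v_2-g).
\]
It preserves $v$, so it extends by the identity on the other factors. It commutes with morphisms and translations of those factors. This defines $\kappa$ and gives the first identity. The homotopy $(\Psi_{sf})_{s\in[0,1]}$ starts at the identity and raises the action by at most $2\sup|f|$, which gives the second.
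\end{proof}

\subsection{The homology of the identity}
For $\bs=\emptyset$, the standard action is
\[
\cA=\tau(\lambda)+\pi\sum_{j,l}(l-a_j(\lambda))|\eta_{j,l}|^2 .
\]
Let $\delta\in\kk$ be small, with all $a_j(\delta)>0$; then $\tau(\delta)>0$. Given $\lambda$, consider the span of the coordinates $\eta_{j,l}$ with $l\leq a_j(\lambda)$. Embed it in $Y$ by $\eta\mapsto(\lambda+\chi(\eta)\delta,\eta)$. Here $\chi$ is an invariant cut-off, equal to $0$ where $\pi\sum a_j(\delta)|\eta_{j,l}|^2\leq2\tau(\delta)$ and to $1$ near infinity. On the image, $\cA\leq\tau(\lambda)$ and $\cA\to-\infty$. Its fundamental class defines $e_\lambda\in A_c$ at level $\tau(\lambda)$, compatibly with $\mathsf r$.

For generic $\lambda$, the class $e_\lambda$ is that of a maximal negative subspace of $Q_\lambda|_{\ker v}$ in any model, so $q^\nu e_\lambda=e_{\lambda+\nu}$. If $\lambda'$ is generic and all $a_j(\lambda'-\lambda)>0$, sliding the cycle from $\lambda$ to $\lambda'$ gives
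\begin{equation}\label{eq:slide}
T^{\tau(\lambda'-\lambda)}e_\lambda=\prod_j\bar a_j^{\lfloor a_j(\lambda')\rfloor-\lfloor a_j(\lambda)\rfloor}\,e_{\lambda'} .
\end{equation}

\begin{lem}\label{lem:free}
The $\cO$-module $A:=\varprojlim A_c$ is free of rank $r$, and $A_c=A/T^c$. Finitely many $e_\lambda$ generate $A$ over $\cO[u]$.
\end{lem}

\begin{proof}
Let $S=\{\lambda_0\}\times Z^g$ be a component, with $g=e^{\lambda_0}$. Near $S$ the action is $\tau(\lambda_0)+(\tau-\mu(z))(\lambda-\lambda_0)$, where $z\in V^g$, plus a non-degenerate Hermitian form. Near $S$, the cycle $e_{\lambda_0}$ can be tilted within the sublevel set onto the negative normal bundle of $S$. So $e_{\lambda_0}$ maps to $1$ under the Thom and Poincar\'e isomorphisms $\loc(S)\simeq H^*(Z^g/K)$.

The ring $H^*(Z^g/K)$ is generated by $u$, and its dimension is the number of vertices of $Z^g/K$. Indeed, a generic component of the toric moment map is a Morse function whose critical points are the vertices and whose negative spaces are complex. The products of the $\bar a_j$ over the negative coordinates at each vertex form a triangular basis. Summing over $g$ gives $N(\emptyset)=r$.

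We thus obtain $r$ classes of the form $P(u)e_\lambda$, hence maps $(\cO/T^c)^r\to A_c$ commuting with $\mathsf r$ and $\mathsf i$. They are isomorphisms for $c\leq\varepsilon$, by Proposition~\ref{prop:short} and Nakayama's lemma. If they are isomorphisms for $c$ and $c'$, then $\mathsf r$ is onto in \eqref{eq:triangle}, so $\partial=0$ and the five lemma applies to $c+c'$.
\end{proof}

\begin{lem}\label{lem:unit}
For $x\in\cG_c(\bs)$, one has $e_\delta x=T^{\tau(\delta)}x$.
\end{lem}

\begin{proof}
The form $P_s(w,v_0):=-t_s(w)-\omega(w,v_0)$, with $t_s(w):=\sum_j\tan(\pi sa_j(\delta))|w_j|^2$, generates $e^{-s\delta}$. Represent $x$ in a model $Q$ with variable $y$, and consider the model $P_s*Q$ over $[0,1]\times B$. Choose a linear equivariant section $\varsigma$ of $v$ on which the maps $w_1,\dots,w_n$ of $Q$ vanish. Put $y':=y+\varsigma(v_0)$. After a change of variable $w'=w+(\text{linear in }y',v_0)$, the action becomes
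\[
\cA(\lambda,y')-\omega(w',v_0)-t_s(w)+s\tau(\delta).
\]
Cross $x$ with the fundamental class of the space $\{v_0=\theta iw'\}$. On that space the two middle terms are non-positive, and they are strictly concave in $w'$ for $(s,\theta)\in[0,1]^2\setminus\{(0,0)\}$. We thus obtain homologous classes in the window shifted by $\tau(\delta)$. For $(s,\theta)=(0,1)$ the class is the image of $T^{\tau(\delta)}x$ under a morphism. For $(s,\theta)=(1,0)$ it is $e_\delta x$.
\end{proof}

By \eqref{eq:slide}, $e_\delta=T^{\tau(\delta)}e_0$. Since $A$ is torsion-free, $1:=e_0$ is a left unit of $A$. Let $A^\circ:=\cO[u]\cdot1$. Formula \eqref{eq:slide} with $\lambda'\in\delta+\Lambda$ shows that $A^\circ$ contains $T^sA$ for some $s$. So $A_\LL:=A\otimes\LL$ is a quotient ring of $\LL[u]$. Let $\bar A$ be the integral closure of $\cO$ in $A_\LL$.

\begin{prop}\label{prop:ss}
The ring $A_\LL$ is a product of fields, and $T^C\bar A\subset A^\circ$ for some $C>0$. The same $C$ can be used for all the fields $\F_p$ with $p$ large.
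\end{prop}

\begin{proof}
Choose a basis $\nu_1,\dots,\nu_k$ of $\Lambda$ with all $a_j(\nu_l)>0$. By \eqref{eq:slide}, the Batyrev polynomials
\[
g_l:=q^{\nu_l}\prod_j\bar a_j^{\,a_j(\nu_l)}-T^{\tau(\nu_l)}
\]
vanish in $A_\LL$. Let $\mathfrak n$ be a maximal ideal of $\LL[u]$ containing them. The logarithmic derivations $\partial_m$ of $\F(\Lambda)$ dual to the basis act coefficientwise on $\LL[u]$, and
\[
\partial_mg_l\equiv\delta_{lm}T^{\tau(\nu_l)}\pmod{\mathfrak n}.
\]
A derivation maps $\mathfrak n^2$ into $\mathfrak n$, so the $g_l$ are independent in the $k$-dimensional space $\mathfrak n/\mathfrak n^2$. They therefore generate $\mathfrak n$ locally. Hence $\LL[u]/(g_l)$ is a product of fields, and so is its quotient $A_\LL$. As $\LL$ is complete, $\bar A$ is a product of valuation rings and is the unit ball of a norm on $A_\LL$. The equivalence of norms gives $C$.

For uniformity, apply the same argument over the fraction field of $\mathcal R:=\Z[\Lambda][T^s:s\geq0]$. In characteristic $0$ the resulting fields are separable, so $J:=\det(\partial g_l/\partial u_m)$ is invertible in them. Thus the ideal $(g_1,\dots,g_k,J)$ of $\mathcal R[u]$ contains a non-zero $D\in\mathcal R$. For large $p$, the valuation of $D$ modulo $p$ is finite and independent of $p$.

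For such $p$, write $g_l(u)-g_l(u')=\sum_mb_{lm}(u_m-u'_m)$, and let $\sum_is_i\otimes s_i'$ be the image of $\det(b_{lm})$ in $A^\circ\otimes A^\circ$. It is killed by each $u_m-u_m'$ and restricts to $J$ on the diagonal. Splitting $A_\LL$ over an algebraic closure, we find $Jy=\sum_i\mathrm{Tr}(ys_i)s_i'$ for all $y\in A_\LL$. For $y\in\bar A$ the traces lie in $\cO$. So $J\bar A\subset A^\circ$, and $D\bar A\subset A^\circ$.
\end{proof}

\subsection{Duality}

\begin{prop}\label{prop:dual}
For regular $\bs$ there is a perfect $\cO$-bilinear pairing
\[
\la\cdot,\cdot\ra:\cG_c(\bs)\times\cG_c(\bs^{-1})\to\cO/T^c,
\]
compatible with $\mathsf r$, such that $\la um,m'\ra=\la m,um'\ra$ and $\la\alpha a,m'\ra=\la a,\beta m'\ra$.
\end{prop}

\begin{proof}
Let $Y_\circ\subset Y$ be the open set of points whose stabilizer is finite, of order invertible in $\F$. It contains the critical points and is preserved by invariant flows and by Thom maps. The proof of Proposition~\ref{prop:short} applies to it. By the five lemma, all windows can therefore be computed with $Y_\circ$, that is, by ordinary cycles in the oriented $\F$-homology manifolds $Y_\circ/K$.

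By (M2), $-\cA$ is an action of $\bs^{-1}$. Take classes $m$ of $\bs$ and $m'$ of $\bs^{-1}$ in the windows $(t-c,t]$ and $(t'-c,t']$. If $t+t'<c$, each cycle misses the boundary of the other. Their intersection number $m\bullet m'\in\F$ is then defined, and it vanishes if $t+t'<0$. It is preserved by morphisms, since $N_-$ and $N_+$ meet once, positively. Set
\[
\la m,m'\ra:=\sum_{\nu\,:\ 0\leq t+t'+\tau(\nu)<c}(q^\nu m\bullet m')\,q^{-\nu}\,T^{t+t'+\tau(\nu)} .
\]
The sum is finite because cycles lie over bounded subsets of $\kk$. As (M2) reverses the parameter, $q^\nu m\bullet m'=m\bullet q^\nu m'$. Bilinearity and the stated identities follow.

For small $c$, both modules have bases supported in disjoint isolating neighborhoods. The matrix of the pairing is then block diagonal, and each block is invertible by Lefschetz duality in an isolating block. After division by $T^c$, all the pairings take values in $\LL/\cO$. Then $\mathsf i$ is adjoint to $\mathsf r$, and $\partial$ is adjoint to $\pm\partial$, both sides being linking numbers. The five lemma gives perfectness for all $c$.
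\end{proof}

\subsection{The upper bound}

\begin{thm}\label{thm:bound}
Let $C$ be as in Proposition~\ref{prop:ss}. For every regular $\bs$ and every $c>0$,
\[
h_\bs(c)\leq rc+4C\,N(\bs).
\]
\end{thm}

\begin{proof}
Let $c':=c+2L$, and let $I\subset A$ be the preimage of $\beta(\cG_{c'}(\bs))$. It is an $A^\circ$-module, finitely generated over $\cO$, and it contains $T^{2L}A$. So $I\bar A=y\bar A$ for some invertible $y\in A_\LL$, and $T^Cy\in A^\circ I=I$. Choose $m\in\cG_{c'}(\bs)$ with $\beta m=T^Cy$.

We claim that the kernel of $\alpha:A\to\cG_{c'}(\bs)$ lies in $T^{c'-2L}I$. If $a$ belongs to it, then $\alpha a=\mathsf ix$ in $\cG_{2c'}(\bs)$ for some $x\in\cG_{c'}(\bs)$. Applying $\beta$ gives $T^{2L}a\in T^{c'}I+T^{2c'}A=T^{c'}I$, as claimed.

Put $z:=T^{2L+C}y^{-1}$. Then $zI\subset T^{2L}A^\circ$. In particular $z\in A$, and
\[
\la I,z\ra=\la zI,1\ra\subset T^{2L}\cO .
\]
By the claim, the functional $\la\cdot,z\ra$ on $A_{c'}$ factors through $\alpha(A_{c'})$. Extend it to $\cG_{c'}(\bs)$. Proposition~\ref{prop:dual} then provides $m'\in\cG_{c'}(\bs^{-1})$ with $\beta m'=z$.

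By Lemma~\ref{lem:cancel}, $T^{2L}\kappa(mm')=T^{2L+2C}$ in $A_{c'}$, so $\kappa(mm')=T^{2C}$ in $A_c$. Associativity and Lemma~\ref{lem:unit} give
\[
\kappa\big(m(m'x)\big)=T^{2C}x\quad\text{for all }x\in\cG_c(\bs).
\]
Thus multiplication by $T^{2C}$ factors through $\cG_c(\bs^{-1}\bs)\simeq A_c$, and its image has length at most $rc$. If $c>2C$, this multiplication is $\mathsf{ir}$, and the cokernels of $\mathsf i$ and $\mathsf r$ both embed in $\cG_{2C}(\bs)$. Its cokernel therefore has length at most $2h_\bs(2C)\leq4CN(\bs)$. If $c\leq2C$, use \eqref{eq:h}.
\end{proof}

\section{Smith inequality}\label{se:smith}

\begin{prop}\label{prop:smith}
Let $\F=\F_p$ be tame, and assume that $\fix(\varphi^p)$ is finite. Then $h_{\bs^p}(pc)\geq p\,h_\bs(c)$ for all $c>0$.
\end{prop}

We prove this by bounding one equivariant length from above and from below.

\subsection{The $\Z/p$-action on an iterated model}
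Let $Q$ be a model over a ball $B\subset\kk$ containing $0$. The $p$-fold product $Q*\dots*Q$, with the same $\lambda$ in each factor, is a model with parameter $p\lambda$. Let $\tilde\cA:\tilde Y\to\R$ be the associated action of $\bs^p$. On $\{\sum v_l=0\}$ the area term $\frac12\sum_{l<l'}\omega(v_l,v_{l'})$ is invariant under cyclic permutations. So $\tilde\cA$ is invariant under $\tilde K:=K\times\Z/p$, and morphisms of $Q$ induce $\tilde K$-equivariant Thom maps. Set
\[
D:=\bigoplus_t\varinjlim H^{\tilde K}(\tilde Y^t,\tilde Y^{t-pc}),\qquad\mathcal D:=\F(\Lambda)\otimes_{\F[\Lambda]}D,
\]
where $q^\nu$ translates $\lambda$ by $\nu$. Let $\theta\in H^2(B\Z/p)$ be the Euler class of the standard character. The ring $H^*(B\Z/p)$ is free of rank $2$ over $\F[\theta]$.

Proposition~\ref{prop:short} holds for $\tilde K$ with the same proof, and the local groups are finitely generated over $\F[\theta]$. A polynomial ring over a valuation ring is coherent \cite[\S7.3]{Gla}. By the exact triangles, $\mathcal D$ is therefore a finitely presented $\cO[\theta]$-module. Let $\ell'$ denote length after extending the coefficients to $\F(\Lambda)(\theta)$. A length is the least valuation of a maximal minor of a presentation matrix, and setting $\theta=0$ can only raise valuations. Hence $\ell'(\mathcal D)\leq\ell(\mathcal D/\theta)$.

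If $\tilde K$ is replaced by $K$, then $D$ becomes $\bigoplus_tG^{(t-pc,t]}(\bs^p)$ with the action of the sublattice $p\Lambda$. As $[\F(\Lambda):\F(p\Lambda)]=p^k$, the corresponding length is $p^kh_{\bs^p}(pc)$. By the Gysin sequence, $\mathcal D/\theta$ embeds in the module built from $\tilde Y\times S^1$. The circle consists of two free orbits of cells, so
\begin{equation}\label{eq:up}
\ell'(\mathcal D)\leq2p^kh_{\bs^p}(pc).
\end{equation}

\subsection{The contribution of the fixed loci}
For each of the $p^k$ elements $\zeta=e^b\in K$ with $\zeta^p=1$, let $\tilde Y_\zeta$ be the set of points $(\lambda,y,\zeta y,\dots,\zeta^{p-1}y)$ of $\tilde Y$. It is the fixed locus of a subgroup $C_\zeta$ with $\tilde K=K\times C_\zeta$. The condition $\sum v_l=0$ says that the $j$-th coordinate $v(y)_j$ vanishes when $a_j(b)\in\Z$. The identity $\sum_{l=1}^{p-1}(p-l)\sin(2\pi ls)=\frac p2\cot\pi s$, for $s\in\frac1p\Z\setminus\Z$, gives
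\[
\tfrac1p\tilde\cA|_{\tilde Y_\zeta}=Q(y)+\sum_jf_j(w_j)+\tfrac14\sum_{a_j(b)\notin\Z}\cot(\pi a_j(b))|v(y)_j|^2+\tau(\lambda).
\]
Replacing the constraints by Lagrange multipliers is a stabilization, compatible with morphisms of $Q$. It turns this function into $\cA-\tau(b)$ for the model $Q*Q'$ with parameter $\lambda+b$. Here $Q'$ generates $e^{-b}$: it is the cotangent form on the coordinates with $a_j(b)\notin\Z$, and $F_0$ on the others.

The analogue of $D$ for $\tilde Y_\zeta$ is therefore
\[
D_\zeta=\Big(\bigoplus_tG^{(t-c,t]}(\bs)\Big)\otimes H^*(B\Z/p),
\]
with the exponents of $T$ multiplied by $p$. Its length $\ell'$ is $2p\,h_\bs(c)$.

Let $\pp_\zeta\subset\F[u,\theta]$ be the kernel of restriction to $C_\zeta$. It acts nilpotently on $D_\zeta$, because $u$ acts nilpotently on short windows and hence on all windows. The $\pp_\zeta$ generate distinct maximal ideals of $\F(\theta)[u]$. Again by short windows, $D\otimes_{\F[\theta]}\F(\theta)$ is killed by an ideal of finite codimension, so it is the direct sum of its localizations. We now show that its localization at $\pp=\pp_\zeta$ has length $\ell'$ at least $2p\,h_\bs(c)$.

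For a complex $K$-space $N$, let $e(N)$ be the Euler class of $N^p/(N^p)^{C_\zeta}$. It is multiplicative in $N$ and invertible at $\pp$. The inclusion $\iota:\tilde Y_\zeta\to\tilde Y$ commutes with the Thom maps of a morphism up to the factor $e(N_-)$. Let $E_-(\lambda)$ be a maximal negative subspace of $Q_\lambda$. The maps $e(E_-(0))^{-1}\iota_*$ commute with all Thom maps, so they define
\[
\bar\iota:(D_\zeta)_\pp\to D_\pp .
\]
The ratio $e(E_-(\nu))/e(E_-(0))$ is independent of the model and multiplicative in $\nu\in\Lambda$. So $\bar\iota$ is $\Lambda$-equivariant once the action on its source is twisted by a character $\Lambda\to\F[u,\theta]_\pp^\times$. On the quotients of the finite $\pp$-adic filtration this character takes values in $\F(\theta)^\times$. There the twist is an automorphism of the coefficient field, so it affects neither finite presentation nor length.

On open sublevel sets, the Gysin restriction satisfies $\iota^!\iota_*=e$, where $e$ is the normal Euler class, which is invertible at $\pp$. Hence the kernel of $\bar\iota$ is killed by $T^s$ for every $s>0$. A finitely presented module over a Novikov ring has no non-zero element with this property. Thus $\bar\iota$ is injective after extension of the coefficients. Summing over $\zeta$ gives
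\[
\ell'(\mathcal D)\geq p^k\cdot2p\,h_\bs(c).
\]
Together with \eqref{eq:up}, this proves Proposition~\ref{prop:smith}.\qed

\section{Proof of the main theorem}\label{se:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\bs$ be a tuple associated with $\varphi$. Since $\beta\alpha=T^{2L}$, we have $r(c-2L)\leq h_\bs(c)\leq cN(\varphi;\F)$. Letting $c\to\infty$ gives $N(\varphi;\F)\geq r$.

Let $\F_p$ be tame, and let $m$ be a power of $p$ such that $\fix(\varphi^m)$ is finite. Take $\varepsilon$ from Proposition~\ref{prop:short} for $\bs$. By \eqref{eq:h}, Proposition~\ref{prop:smith} and Theorem~\ref{thm:bound},
\[
m\varepsilon N(\varphi;\F_p)=m\,h_\bs(\varepsilon)\leq h_{\bs^m}(m\varepsilon)\leq rm\varepsilon+4C\,N(\varphi^m;\F_p).
\]
Therefore
\begin{equation}\label{eq:growth}
N(\varphi^m;\F_p)\geq\frac{\varepsilon m}{4C}\big(N(\varphi;\F_p)-r\big).
\end{equation}
Assume now that $N(\varphi;\F)>r$. The count depends only on the characteristic of $\F$.

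Suppose that $\F=\Q$. By universal coefficients, $N(\varphi;\F_p)>r$ for every tame $\F_p$. For large $p$, neither $\varepsilon$ nor $C$ depends on $p$. If $\fix(\varphi^p)=\fix(\varphi)$ and $p$ is large, Lemma~\ref{lem:iter} bounds $N(\varphi^p;\F_p)$ independently of $p$. By \eqref{eq:growth}, this can happen for only finitely many $p$.

Suppose that $\F=\F_p$ and that only finitely many points have a power of $p$ as period. Choose $j_0$ so that $\varphi^{p^{j_0}}$ fixes them all, and so that no lift of $\varphi^{p^{j_0}}$ has an eigenvalue $\neq1$ of $p$-power order. By Lemma~\ref{lem:iter}, $N(\varphi^{p^j};\F_p)$ is bounded for $j\geq j_0$. This contradicts \eqref{eq:growth}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Assume that $\varphi$ has finitely many periodic points. For a subgroup $H\subset K$ with $Z^H\neq\emptyset$, the space $Z^H/K$ is a toric orbifold. The restriction of $\varphi$ to it is Hamiltonian, with non-degenerate orientable fixed points. Theorem~\ref{thm:main} and Lemma~\ref{lem:nondeg} give
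\[
\sum_{x\in\fix(\varphi),\ \Gamma_x\supset H}|\Gamma_x|=\sum_{x\text{ vertex},\ \Gamma_x\supset H}|\Gamma_x| .
\]
By descending induction on $H$, there are as many fixed points as vertices with isotropy group exactly $H$.
\end{proof}

\appendix
\section{Local homology of a fixed point}\label{se:local}

Let $\Gamma$ be a finite abelian group, $U$ a Hermitian $\Gamma$-space, and $\psi$ an equivariant symplectic germ at $0$ for which $0$ is an isolated fixed point. The group of equivariant symplectic germs fixing $0$ is connected. So $\psi$ is generated by a germ $F_\psi=F_{f_1}*\dots*F_{f_n}$ vanishing at $0$. Writing $F^\circ$ for the restriction of a generating function to $\{v=0\}$, we define the $\Gamma$-module
\[
\loc(\psi;\F):=H_*\big(\{F_\psi^\circ\leq0\},\{F_\psi^\circ\leq0\}\setminus0;\F\big),
\]
and ignore its grading. For trivial $\Gamma$ this is the usual local homology of a fixed point. The integral version is finitely generated \cite{GM}, so the dimension is bounded independently of $\F$.

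We use three facts about invariant germs of generating functions of Lagrangians in $\bar U\times U$ through $(0,0)$. Real fibre variables are allowed.

(a) Two germs generating the same Lagrangian become fibrewise isomorphic after adding non-degenerate invariant quadratic forms. This is H\"ormander's theorem \cite[\S3.1]{Hor}, whose proof becomes equivariant by averaging.

(b) Let $(\phi_s)$ be a path of equivariant symplectic germs fixing $0$, with $\phi_0=\mathrm{id}$, and put $F_s:=F_{\phi_s^{-1}}*F*F_{\phi_s}$. Then the $F_s^\circ$ are equivariantly isomorphic. Indeed, on the fibre-critical set, $\partial_sF_s=\pm(H_s(z')-H_s(z))$, where $H_s$ generates the path. This vanishes when $v=0$, and to second order at the origin. So $\partial_sF_s^\circ=\ud F_s^\circ(X_s)$ for an invariant field $X_s$ vanishing at $0$, and Moser's argument applies.

(c) Let $\chi:\Gamma\to\{\pm1\}$ be non-trivial, and suppose that the $\chi$-part $E_\chi$ of the Hessian generates the graph of a linear map $A_\chi$. Split $E_\chi=U_\chi\oplus(\ker v)_\chi$. Extend the initial point $z$ linearly off the fibre-critical space. Let $\epsilon_\chi$ be the sign of the determinant of $y\mapsto(z(y),\text{fibre gradient at }y)$. This sign is constant in families and equals $+1$ for Hermitian forms. It thus equals $+1$ for $F_\psi$, as one sees by scaling the $\ud^2f_j$ to $0$. Adding a quadratic form multiplies $\epsilon_\chi$ by $(-1)^i$, where $i$ is the index of its $\chi$-part. Moreover $\Gamma$ acts on the orientation of the negative space of that form by the product of the $\chi^i$. Consequently, when two germs in (a) have the same signs $\epsilon_\chi$, their local homologies agree as $\Gamma$-modules.

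These facts show that $\loc(\psi;\F)$ depends neither on the $f_j$ nor on the chart.

\begin{lem}\label{lem:local}
If the critical orbit $S$ of $\cA$ corresponds to a lift $\psi$ at $x$, then $\loc(S)\simeq\loc(\psi;\F)^{\Gamma_x}$.
\end{lem}

\begin{proof}
The group $\loc(S)$ is the $\Gamma_x$-invariant part of the local homology of $\cA$ on a slice at a point $(\lambda,z)$ of $S$. Regard $\lambda$ as a fibre variable of $F:=Q+\sum f_j+\tau(\lambda)$, so that $F^\circ=\cA$. By \eqref{eq:HJ}, $F$ generates the germ at $(z,z)$ of the set of pairs in $Z\times Z$ whose local $K$-orbits are related by $\psi$.

Translate $z$ to $0$ and write $V=(\kk z\otimes\C)\oplus U$. The coisotropic germ $Z$ can be straightened to $\kk z\oplus U$ by an equivariant symplectic germ, to which (b) applies. The Lagrangian becomes the product of $\kk z\times\kk z$ with the graph of $\psi$. It has a generating function $F'$ with $F'^\circ=F_\psi^\circ\oplus0_{\R^k}$. The variables coming from $\kk$ are fixed by $\Gamma_x$, so all the signs $\epsilon_\chi$ of $F$ and $F'$ equal $+1$. By (a), $F^\circ$ and $F'^\circ$ are stably isomorphic. The isomorphism matches their critical manifolds, and hence their restrictions to slices. We conclude by (c).
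\end{proof}

The same proof applies to the homogeneous families of \cite{All2}, where the radial variable is a Lagrange multiplier for the zero level. So the two counts agree on $\CP(\mathbf q)$.

\begin{lem}\label{lem:nondeg}
If $\ud\psi$ does not have the eigenvalue $1$, then $\loc(\psi;\F)$ is a line. The group $\Gamma$ acts on it by the product of the $\chi$ with $\det(1-A_\chi)<0$.
\end{lem}

\begin{proof}
The local homology is the orientation line of the negative space of $\ud^2F_\psi^\circ$. On the fibre-critical space of $E_\chi$ we have $v=(A_\chi-1)z$. Since $\epsilon_\chi=1$, the determinant of the $\chi$-part of $\ud^2F_\psi^\circ$ has the sign of $\det(1-A_\chi)$.
\end{proof}

The last lemma is the classical iteration argument of Gromoll and Meyer.

\begin{lem}\label{lem:iter}
Let $x\in\fix(\varphi)$ be isolated in $\fix(\varphi^m)$, with $m$ prime to $|\Gamma_x|$. Assume that no lift of $\varphi$ at $x$ has an $m$-th root of unity other than $1$ as an eigenvalue. Then the contribution of $x$ to $N(\varphi^m;\F)$ is at most $\sum_g\dim\loc(\psi_g;\F)$.
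\end{lem}

\begin{proof}
The lifts of $\varphi^m$ are the $\psi_g^m$. For $\psi=\psi_g$, the function $(F_\psi*\dots*F_\psi)^\circ$ is $\Z/m$-invariant and restricts to $mF_\psi^\circ$ on the diagonal. The kernel of its Hessian is $\ker(\ud\psi^m-1)=\ker(\ud\psi-1)$, so it lies in the diagonal. By the splitting lemma, the function is isomorphic to $mF_\psi^\circ$ plus a non-degenerate quadratic form. Hence $\dim\loc(\psi^m;\F)=\dim\loc(\psi;\F)$.
\end{proof}

\end{document}
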